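\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\title[Linear cocycles over higher rank actions]{Superrigidity for Linear Cocycles: Higher Rank Abelian Actions}
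\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a noncommutative version of the cocycle rigidity theorem of Katok and Spatzier. Consider a higher rank Weyl chamber flow on a compact irreducible quotient, or a totally ergodic Anosov action of $\Z^k$, $k\geq2$, by automorphisms of a nilmanifold. We show that every H\"older linear cocycle over such an action is H\"older cohomologous to a constant, up to a compact group. No smallness or bunching is assumed. As a consequence, the measurable transfer map in Zimmer's superrigidity theorem is H\"older, up to a compact group, for H\"older cocycles over $\SL_n(\Z)\curvearrowright\mathbb T^n$, $n\geq 3$.
\end{abstract}

\maketitle

\section{Introduction}

The study of cocycles starts from a simple rigidity question. Given a linear extension of a group action, can one choose coordinates in the fibers so that the extension no longer depends on the base point? Let an abelian group $A$ act on a compact manifold $X$, and let $E\to X$ be a H\"older vector bundle of rank $d$. A \emph{H\"older linear cocycle} is a continuous family of isomorphisms $\cA(a,x):E_x\to E_{ax}$, H\"older in $x$ locally uniformly in $a$, such that
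\[
\cA(a+b,x)=\cA(a,bx)\,\cA(b,x).
\]
It is \emph{cohomologous to a constant} if there are frames $P(x):\R^d\to E_x$ and a homomorphism $\rho:A\to\GL_d(\R)$ with $\cA(a,x)P(x)=P(ax)\rho(a)$.

The answer depends on the rank of $A$. Over a single Anosov diffeomorphism, every H\"older map $X\to\GL_d(\R)$ generates a cocycle. Its Lyapunov exponents usually vary with the invariant measure, and its Oseledets splitting need not be continuous.

In higher rank, Katok and Spatzier proved that every real valued H\"older cocycle over a standard Anosov action is cohomologous to a constant \cite{KS}. Carrasco and Rodriguez-Hertz recently obtained a coarse version of this phenomenon for the quasicocycles induced by quasimorphisms of uniform lattices, and deduced from it a theorem of Burger and Monod \cite{CRH}. For matrix valued cocycles, the general results known to us assume smallness or bunching, and so assume that the Lyapunov exponents are close to one another. Our purpose is to treat all H\"older linear cocycles over the following actions.

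\begin{definition}
Let $k\geq2$. An action of $A$ on $X=G/\Gamma$ is
\begin{itemize}
\item of \emph{type} (N) if $X$ is a compact nilmanifold and $A=\Z^k$ acts by automorphisms, with every nonzero element ergodic and some element Anosov;
\item of \emph{type} (W) if $G$ is a connected semisimple Lie group of real rank $k$, with finite center and no compact factors, $\Gamma$ is an irreducible uniform lattice, and $A\cong\R^k$ is the identity component of a maximal split torus, acting by left translations.
\end{itemize}
\end{definition}

\begin{maintheorem}\label{thm:A}
Let $\cA$ be a H\"older linear cocycle of rank $d$ over an action of type \textup{(N)} or \textup{(W)}. There exist a compact subgroup $K<\GL_d(\R)$, a continuous homomorphism $\rho:A\to\GL_d(\R)$ commuting with $K$, and a H\"older field $P(x)$ of frames modulo $K$, such that
\[
\cA(a,x)P(x)=P(ax)\rho(a)\qquad\text{for all }a\in A,\ x\in X.
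\]
\end{maintheorem}

This is the conclusion of Zimmer's cocycle superrigidity theorem, for an abelian acting group and in the H\"older category. The H\"older exponent of $P$ may be smaller than that of $\cA$. Flat bundles associated with orthogonal representations of $\Gamma$ show that $K$ cannot be omitted. Cocycles over the usual Weyl chamber flow, which is a quotient of a type (W) action by a compact group, are covered by lifting them to $G/\Gamma$.

The main step needs no hyperbolicity. It applies to all exponentially mixing affine actions (see Section \ref{sec:setup}), for instance to the restriction of a type (W) action to any closed subgroup of rank two.

\begin{maintheorem}\label{thm:B}
Let $A=\Z^k$ or $\R^k$, $k\geq2$, act affinely and with exponential mixing on a compact homogeneous space $G/\Gamma$. Every H\"older linear cocycle has an invariant H\"older splitting $E=\bigoplus_\chi E_\chi$, indexed by finitely many linear functionals $\chi$ on $\R^k$, such that for every $\eps>0$
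\[
C_\eps^{-1}e^{\chi(a)-\eps|a|}\|v\|\leq\|\cA(a,x)v\|\leq C_\eps e^{\chi(a)+\eps|a|}\|v\|
\qquad(a\in A,\ v\in E_{\chi,x}).
\]
In particular, all invariant measures have the same Lyapunov exponents.
\end{maintheorem}

There is also a consequence for actions of lattices.

\begin{maincorollary}\label{cor:C}
Let $\Lambda$ be a lattice in $L$, the group of real points of a simply connected semisimple algebraic group whose simple factors have real rank at least two. Let $\Lambda$ act by automorphisms on a compact nilmanifold $X$, and suppose that some subgroup acts with type \textup{(N)}. For every H\"older cocycle $\cA:\Lambda\times X\to\GL_d(\R)$ there are a continuous representation $\pi:L\to\GL_d(\R)$, a compact group $K$ commuting with $\pi$, and a H\"older map $P:X\to\GL_d(\R)/K$ such that
\[
\cA(g,x)P(x)=P(gx)\pi(g)\qquad\text{for all }g\in\Lambda,\ x\in X.
\]
\end{maincorollary}

For example, this applies to finite index subgroups of $\SL_n(\Z)$ acting on $\mathbb T^n$, $n\geq3$.

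We now compare these statements with earlier work; see \cite{KN} for a general account. Katok, Ni\c tic\u a and T\"or\"ok proved rigidity of small Lie group valued cocycles over totally nonsymplectic actions \cite{KNT}, and Damjanovi\'c and Xu treated bunched cocycles with values in diffeomorphism groups \cite{DX}. Damjanovi\'c and Katok introduced the method of cycles of holonomies for higher rank actions \cite{DK}, which was developed further by Vinhage and Wang \cite{VW}. Section \ref{sec:proof} follows that method. It requires holonomies, which a general cocycle is not known to have beforehand. Theorem \ref{thm:B} supplies them.

For a single hyperbolic system, Kalinin showed that periodic data control the growth of a linear cocycle \cite{Ka}, and DeWitt and Gogolev obtained a dominated splitting from constant periodic data \cite{DG}. In Theorem \ref{thm:B} the constancy of periodic data is part of the conclusion. For the derivative cocycle of a smooth Anosov action on a nilmanifold, Theorem \ref{thm:B} is contained in the global rigidity theorem of Rodriguez Hertz and Wang \cite{RHW}. As for Corollary \ref{cor:C}, the measurable statement is due to Zimmer, in the form given by Fisher and Margulis \cite{FM}. They also proved continuity of the transfer map for perturbations of constant cocycles. Feres and Labourie obtained regularity on open dense sets, under additional hypotheses \cite{FL}.

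Our point of departure is the strategy of \cite{CRH}: work along the walls of Weyl chambers, use Ratner's theorem to reach Haar measure, and reassemble the information from the walls. We also borrow the idea of Brown, Fisher and Hurtado of averaging an invariant measure along unipotent subgroups while keeping track of exponents \cite{BFH}, and Kaimanovich's description of Oseledets' theorem in a symmetric space \cite{Kai}. The new ingredient is a removable singularity argument in the plane of the acting group, loosely reminiscent of the quasi-flats with holes of Eskin and Farb \cite{EF}.

\subsection{Outline of the proof}

Let $A=\Z^2$. Each orbit of the cocycle defines a map from $A$ to the symmetric space $\GL_d(\R)/\mathrm O_d$. At large scale, an orbit that is typical for an invariant measure $\mu$ gives a flat, whose metric is a quadratic form $q_\mu$. We show that $q_\mu$ equals the form $q$ of Haar measure.

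To do this, we perturb a $\mu$-typical point at random by an amount $e^{-n}$, and rescale $A$ by $1/n$. This divides the plane into three regions. Inside a convex polygon $\Delta$ the orbit shadows the original one, and the metric is $q_\mu$. Far from $\Delta$, exponential mixing shows that the metric is $q$. In between, the theorem of Mozes and Shah shows that the orbit follows measures with more unipotent invariance than $\mu$, so by induction lengths are at most those of $q$.

Nonpositive curvature forbids shortcuts through a hole in a flat plane, which gives $q_\mu\geq q$. Along the edges of $\Delta$ we have $q_\mu\leq q$. Two of the edges are not parallel, so $q_\mu=q$. The same construction, started at an arbitrary point, then gives Theorem \ref{thm:B}.

Each bundle $E_\chi$ now has holonomies. These generate a central extension of $G$, so $E_\chi$ is a homogeneous bundle. Finally we show that its isotropy representation is bounded.

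\subsection{A nonlinear question}

Theorem \ref{thm:B} removes bunching only for linear fibers. For an action on a bundle of compact manifolds, the derivative along the fibers is a linear cocycle over a base that is not homogeneous, and our argument does not apply.

\begin{question}
Consider a H\"older cocycle with values in $\mathrm{Diff}^\infty(S^1)$ over an action of type (N) or (W). Does its structure group reduce continuously to a finite dimensional Lie group of homeomorphisms?
\end{question}

\section{Linear cocycles and their singular values}\label{sec:setup}

\subsection{Affine actions and their weights}

Let $G$ be a connected, simply connected Lie group with a right invariant metric, let $\Gamma<G$ be a uniform lattice, and let $m$ be the Haar probability measure on $X=G/\Gamma$. In case (W) we replace $G$ by its universal cover, which does not change $X$.

An action of $A=\Z^k$ or $\R^k$ is \emph{affine} if $a(gx)=\phi_a(g)(ax)$ for a continuous homomorphism $a\mapsto\phi_a\in\operatorname{Aut}(G)$. It is \emph{exponentially mixing} if for each $\theta\in(0,1]$ there are $C,\eta>0$ such that
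\begin{equation}\label{eq:mix}
\Big|\int f(ax)h(x)\,dm-\int f\,dm\int h\,dm\Big|\leq Ce^{-\eta|a|}\|f\|_\theta\|h\|_\theta
\end{equation}
for all $\theta$-H\"older $f,h$. Actions of type (N) have this property by \cite{GS}. For type (W) it follows from the strong spectral gap for irreducible lattices (see \cite{KeSa}) and \cite[Appendix]{KM}.

Write $\g=\g_0\oplus\bigoplus_{\alpha\neq0}\g_\alpha$, where the \emph{weights} $\alpha$ are linear functionals on $\R^k$ and $e^{-\alpha(a)}d\phi_a$ grows at most polynomially on $\g_\alpha$. A \emph{coarse weight} is a functional $\gamma$ of norm one that is a positive multiple of a weight. Let $U^\gamma$ be the connected subgroup with Lie algebra $\bigoplus_{t>0}\g_{t\gamma}$. It is simply connected, nilpotent and $\Ad$-unipotent; we write $|u|=|\log u|$ for its elements. For $a\in\R^k$, let $U_a^{\pm}$ be the connected subgroup with Lie algebra $\bigoplus_{\pm\alpha(a)>0}\g_\alpha$. For $z\in\R^k$, let $[z]\in A$ be its integer part if $A=\Z^k$, and $[z]=z$ otherwise.

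\subsection{Rescaled singular values}

Realize $E$ as a H\"older subbundle of some $X\times\R^N$. We regard a map between fibers as an $N\times N$ matrix that vanishes on the orthogonal complement of its domain. Fix a H\"older exponent $\theta$ for $\cA$.

Let $\sigma(a,x)\in\R^d$ be the decreasing list of logarithms of the singular values of $\cA(a,x):E_x\to E_{ax}$. Then $|\sigma(a,x)|\leq C(1+|a|)$ and $\|\sigma(a,\cdot)\|_\theta\leq Ce^{C|a|}$. Horn's majorization inequalities give, for the Euclidean norm,
\begin{equation}\label{eq:horn}
|\sigma(a+b,x)|\leq|\sigma(a,x)+\sigma(b,ax)|.
\end{equation}
For $z,z'\in\R^k$ define
\[
v_n(x;z,z')=\tfrac1n\,\sigma\big([nz']-[nz],\,[nz]x\big).
\]
Up to an error $O(1/n)$, these functions are Lipschitz in $(z,z')$, uniformly in $n$ and $x$.

Let $\mu$ be an $A$-invariant probability measure. By Oseledets' theorem for commuting maps \cite{BRHW}, for $\mu$-almost every $x$ there are linear functionals $\chi_1^x,\dots,\chi_d^x$ such that $\frac1n\sigma([na],x)$ converges to the decreasing rearrangement $\lambda_x(a)$ of $(\chi_i^x(a))_i$. By invariance,
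\begin{equation}\label{eq:osel}
v_n(x;z,z')\longrightarrow\lambda_x(z'-z)\quad\text{in }L^2(\mu).
\end{equation}
The function
\[
q_\mu(a)=\int|\lambda_x(a)|^2\,d\mu(x)
\]
is a positive semidefinite quadratic form on $\R^k$, and is affine in $\mu$. When the action is mixing, $\lambda_x$ is $m$-almost everywhere constant. We denote its value by $\lambda$, and put $q=q_m$ and $|a|_q=\sqrt{q(a)}$.

Now let $(\nu_n)$ be any sequence of probability measures on $X$. After passing to a subsequence, the limit
\[
D(z,z')=\lim_n\|v_n(\cdot\,;z,z')\|_{L^2(\nu_n)}
\]
exists for all $z,z'$ and is continuous. We call it a \emph{limit metric} of $(\nu_n)$.

\begin{lemma}\label{lem:cat}
$D$ is the pullback of the distance of a $\mathrm{CAT}(0)$ space. In particular it satisfies the triangle inequality, and:
\begin{enumerate}
\item for any four points, $D_{13}^2+D_{24}^2\leq D_{12}^2+D_{23}^2+D_{34}^2+D_{41}^2$, where $D_{ij}=D(z_i,z_j)$;
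\item if $D(z,z')=|z-z'|_q$ for all nearby points of a segment, then the same holds for its endpoints.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal P=\GL_d(\R)/\mathrm O_d$ be the space of inner products on $\R^d$, and trivialize $E$ by a Borel orthonormal frame. Send $z$ to the function whose value at $x$ is the pullback of the inner product by $\cA([nz],x)$. This maps $\R^k$ to $L^2(X,\nu_n;\mathcal P)$, which is $\mathrm{CAT}(0)$ \cite{KoS}. The distance between the images of $z$ and $z'$ is $n\|v_n(\cdot\,;z,z')\|_{L^2(\nu_n)}$. Rescale by $1/n$ and take an ultralimit. Then (1) is the quadrilateral inequality \cite[\S2.1]{KoS}, and (2) holds because local geodesics are geodesics \cite[II.1.4]{BH}.
\end{proof}

In the next two lemmas, $z_t=z+t(z'-z)$.

\begin{lemma}\label{lem:avg}
Let $\bar\nu_n$ be the average of the measures $[nz_t+\sqrt n\,c]_*\nu_n$ over $t\in[0,1]$ and over $c$ in the unit ball of $\R^k$. Every accumulation point $\bar\nu$ of $(\bar\nu_n)$ is $A$-invariant, and $D(z,z')^2\leq q_{\bar\nu}(z'-z)$.
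\end{lemma}

\begin{proof}
Invariance comes from the average over $c$. Put $w=z'-z$ and fix $\ell\geq1$. Translate the segment $[nz,nz']$ by $\sqrt n\,c$, and cut it into pieces with displacement $\ell w$, leaving a shorter piece at each end. Apply the triangle inequality in $L^2(\nu_n)$. Then average over $c$ and over the position of the first cut, and use the Cauchy--Schwarz inequality. This gives
\[
\|v_n(\cdot\,;z,z')\|_{L^2(\nu_n)}\leq\tfrac1\ell\big(\|\sigma([\ell w],\cdot)\|_{L^2(\bar\nu_n)}+C\big)+o(1).
\]
Let $n\to\infty$, and then $\ell\to\infty$.
\end{proof}

The last lemma is a finite time form of a standard perturbation estimate; compare \cite{Ka}.

\begin{lemma}\label{lem:shadow}
Let $x_n,y_n\in X$, $\xi\in\R^d$ and $\delta>0$. Suppose that for all $0\leq s<t\leq1$,
\[
v_n(x_n;z_s,z_t)\to(t-s)\xi\qquad\text{and}\qquad d([nz_t]x_n,[nz_t]y_n)\leq e^{-\delta n}.
\]
Then $v_n(y_n;z,z')\to\xi$.
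\end{lemma}

\begin{proof}
By equicontinuity, the convergence is uniform in $s,t$. Fix $j\leq d$ and put $a_i=[nz_{i/n}]$. For $1\leq i\leq n$ let
\[
B_i=e^{-(\xi_1+\dots+\xi_j)}\,{\textstyle\bigwedge^j}\cA(a_i-a_{i-1},a_{i-1}x_n),
\]
and define $B_i'$ in the same way from $y_n$. Every product of consecutive $B_i$ has norm $e^{o(n)}$, uniformly, and $\|B_i'-B_i\|\leq Ce^{-\theta\delta n}$. Expanding the product of the $B_i'$, we get
\[
\|B_n'\cdots B_1'-B_n\cdots B_1\|\leq e^{o(n)}\big((1+e^{o(n)-\theta\delta n})^n-1\big)\leq e^{-\theta\delta n/2}
\]
for large $n$. Hence $\frac1n\log\|B_n'\cdots B_1'\|\to0$ for every $j$, which is the claim.
\end{proof}

\section{Lyapunov exponents for mixing affine actions}\label{sec:exponents}

In this section we prove Theorem \ref{thm:B}. Until its last subsection, $A=\Z^2$ acts affinely with exponential mixing.

\subsection{Random perturbations}

On each $U^\gamma$, and on $\g_0$, fix a smooth compactly supported probability density that is positive at the identity. Let $\tilde u_\gamma\in U^\gamma$ and $Y\in\g_0$ be independent samples. Let $b_\gamma$ be the unit vector with $\gamma(b_\gamma)=1$, and put $u_\gamma=\phi_{[-nb_\gamma]}(\tilde u_\gamma)$. For an ordered set $\Psi$ of coarse weights, define
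\[
p_n=\exp(e^{-n}Y)\prod_{\gamma\in\Psi}u_\gamma,
\qquad
\Delta=\{z\in\R^2:\gamma(z)\leq1\text{ for all }\gamma\in\Psi\}.
\]
The convex set $\Delta$ contains the unit disc. Suppose that $a_n\in A$ and $a_n/n\to z$. Then:
\begin{itemize}
\item $\phi_{a_n}(\exp(e^{-n}Y))\to e$ exponentially fast, and so does $\phi_{a_n}(u_\gamma)$ if $\gamma(z)<1$;
\item if $\gamma(z)>1$, the law of $\phi_{a_n}(u_\gamma)$ is asymptotically invariant in total variation under left translations of $U^\gamma$, and its support eventually contains any given compact subset of $U^\gamma$.
\end{itemize}
In particular, $\phi_{[nz]}(p_n)\to e$ exponentially fast, uniformly for $z$ in a compact subset of the interior of $\Delta$.

\begin{lemma}\label{lem:far}
Let $\mu_n$ be probability measures invariant under $U^\gamma$ for all $\gamma\notin\Psi$. Let $\nu_n$ be the law of $p_nx$, where $x$ has law $\mu_n$ and is independent of $p_n$, and let $D$ be a limit metric of $(\nu_n)$.
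\begin{enumerate}
\item There is $R$ such that for $|z|\geq R$ and $|a|\leq1$ we have $[nz]_*\nu_n\to m$, and $\|v_n(\cdot\,;z,z+a)-\lambda(a)\|_{L^2(\nu_n)}\to0$.
\item For every $a\neq0$ and all large $T$, we have $D(-Ta,Ta)\geq2T|a|_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying $p_n$ on the right by the missing factors $u_\gamma$, $\gamma\notin\Psi$, does not change $\nu_n$. The product map $\g_0\times\prod_\gamma U^\gamma\to G$ is a diffeomorphism near the identity. Hence $\nu_n$ has a density whose Lipschitz norm is at most $e^{Cn}$. The function
\[
f_n=\big|\tfrac1n\sigma([n(z+a)]-[nz],\cdot)-\lambda(a)\big|^2
\]
has H\"older norm at most $e^{Cn}$, and $\int f_n\,dm\to0$. Here $C$ does not depend on $z$, so (1) follows from \eqref{eq:mix} once $\eta R>2C$.

By (1) and Lemma \ref{lem:cat}(2), $D(z,z')=|z-z'|_q$ whenever the segment $[z,z']$ avoids the disc of radius $R$. Choose $b$ linearly independent of $a$, and consider the parallelogram with vertices $-Ta$, $Ta$, $T(a+b)$, $T(b-a)$. For large $T$, both diagonals and all sides except the first avoid that disc. Comparing Lemma \ref{lem:cat}(1) with the parallelogram law for $q$ gives (2).
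\end{proof}

\subsection{Homogeneous measures}

Let $\cQ$ be the set of probability measures on $X$ that are ergodic for the group generated by the $\Ad$-unipotent one-parameter subgroups preserving them. It contains the point masses, and both $G$ and $A$ act on it. For $\zeta\in\cQ$, let $H_\zeta$ be the identity component of its stabilizer in $G$.

\begin{theorem}[Ratner \cite{Ra}; Mozes--Shah \cite{MS}]\label{thm:MS}
Each $\zeta\in\cQ$ is the invariant probability measure on a closed orbit of $H_\zeta$. The set $\cQ$ is compact. If $\zeta_i\to\zeta$ in $\cQ$, there are $g_i\to e$ such that $\supp\zeta_i\subset g_i\supp\zeta$ for all large $i$.
\end{theorem}

It follows that $\cQ_s=\{\zeta\in\cQ:\dim H_\zeta\geq s\}$ is compact. Moreover, if $\zeta_i\to\zeta$ and all these measures have the same dimension, then $\zeta_i=g_i\zeta$ for large $i$, so the Riemannian volumes of the supports are bounded. Consequently,
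\begin{equation}\label{eq:vol}
\text{measures of dimension $s$ whose volumes tend to $\infty$ accumulate only in }\cQ_{s+1}.
\end{equation}
Let $\cM_s$ be the compact convex set of barycenters of probability measures on $\cQ_s$. Thus $\cM_0$ consists of all probability measures on $X$.

\begin{lemma}\label{lem:out}
Let $\zeta\in\cQ$, $H=H_\zeta$ and $s=\dim H$. Let $\Psi$ consist of the $\gamma$ with $U^\gamma\not\subset H$, ordered so that those for which $U^\gamma$ does not normalize $H$ come first. Suppose that $a_n/n\to z\notin\Delta$, with $\gamma(z)\neq1$ for all $\gamma\in\Psi$. Then the expectations of the random measures $\phi_{a_n}(p_n)\zeta$ accumulate only in $\cM_{s+1}$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the first element of $\Psi$ with $\gamma(z)>1$. The factors of $\phi_{a_n}(p_n)$ that precede it tend to $e$, and can be discarded. Let $g_n$ be the product of the remaining factors.

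Suppose first that $U^\gamma$ does not normalize $H$. Let $\omega\in\bigwedge^s\g$ be a unit vector representing the Lie algebra of $H$. Translation by $g$ multiplies the volume of $\supp\zeta$ by $\|\Ad(g)\omega\|$. Now $\Ad(g_n)\omega$ is a polynomial of bounded degree in the variables $\log\tilde u_\beta$. Its supremum on their support tends to infinity, as one sees by setting $\tilde u_\beta=e$ for $\beta\neq\gamma$, because $\Ad(u)\omega$ is a nonconstant polynomial on $U^\gamma$. The polynomials of bounded degree and supremum one form a compact set, and the zero set of each is null. Hence $\|\Ad(g_n)\omega\|\to\infty$ in probability, and \eqref{eq:vol} gives the conclusion.

Suppose now that $U^\gamma$ normalizes $H$. By the choice of order, so does $g_n$. Let $\Pi$ be a limit of the laws of $g_n\zeta$ on $\cQ_s$. It is $U^\gamma$-invariant, and is carried by $H$-invariant measures. Consider a $U^\gamma$-ergodic component of $\Pi$. If it is carried by $\cQ_{s+1}$, its barycenter is in $\cM_{s+1}$. Otherwise it is carried by measures $\zeta'$ with $H_{\zeta'}=H$. Its barycenter is then invariant under $H$ and $U^\gamma$, and ergodic under the group generated by $U^\gamma$ and the unipotent one-parameter subgroups of $H$. Since $U^\gamma\not\subset H$, this barycenter belongs to $\cQ_{s+1}$.
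\end{proof}

\subsection{Removing the hole}

\begin{proposition}\label{pro:q}
Every $A$-invariant probability measure $\mu$ satisfies $q_\mu=q$.
\end{proposition}

\begin{proof}
We prove this for $\mu\in\cM_s$ by downward induction on $s$. For $s=\dim X$ we have $\mu=m$. Assume the statement for $\cM_{s+1}$, and let $\mu\in\cM_s$ be invariant.

By the Markov--Kakutani theorem, $\mu$ is the barycenter of an $A$-invariant probability measure $\Pi$ on $\cQ_s$. The following Borel functions of $\zeta$ are $A$-invariant and take finitely many values: the dimension of $H_\zeta$, the set $\Psi$ of Lemma \ref{lem:out}, and the set of $\gamma$ such that $U^\gamma$ normalizes $H_\zeta$. As $q_\mu$ is affine in $\mu$, we may assume that they are $\Pi$-almost everywhere constant, and that the dimension is $s$. Then $\mu$ is $U^\gamma$-invariant for $\gamma\notin\Psi$.

Order $\Psi$ as in Lemma \ref{lem:out}. Let $\nu_n$ be the law of $p_nx$, with $x$ of law $\mu$, and let $D$ be a limit metric. For $z$ in the interior of $\Delta$ we have $[nz]_*\nu_n\to\mu$. If $\Delta$ is unbounded, Lemma \ref{lem:far}(1) therefore gives $\mu=m$. So we may assume that $\Delta$ is a compact polygon. We claim that
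\begin{align}
D(z,z')^2&=q_\mu(z'-z)&&\text{if }z,z'\in\Delta,\label{eq:in}\\
D(z,z')^2&\leq q(z'-z)&&\text{if $[z,z']$ misses the interior of }\Delta.\label{eq:out}
\end{align}

For \eqref{eq:in} we may assume, by continuity, that $z,z'$ are interior points. By \eqref{eq:osel} and equicontinuity there is a subsequence along which $v_n(x;z_r,z_t)\to(t-r)\lambda_x(z'-z)$ for almost every $x$ and all $r<t$. Lemma \ref{lem:shadow} gives $v_n(p_nx;z,z')\to\lambda_x(z'-z)$, and \eqref{eq:in} follows by dominated convergence.

For \eqref{eq:out} we may assume that the segment misses $\Delta$ and is not contained in a line $\{\gamma=1\}$. By the invariance of $\Pi$,
\[
a_*\nu_n=\int\mathbb E\big[\phi_a(p_n)\zeta\big]\,d\Pi(\zeta)\qquad(a\in A).
\]
Lemma \ref{lem:out} applies to $a_n=[nz_t+\sqrt n\,c]$ for all $c$ and all but finitely many $t$. Since $\cM_{s+1}$ is compact and convex, dominated convergence shows that the measure $\bar\nu$ of Lemma \ref{lem:avg} belongs to $\cM_{s+1}$. By induction $q_{\bar\nu}=q$, which proves \eqref{eq:out}.

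Now fix $a\neq0$, and let $\tau>0$ be the length of the interval $\{t:ta\in\Delta\}$. For large $T$, Lemma \ref{lem:far}(2) and the two claims give
\[
2T|a|_q\leq D(-Ta,Ta)\leq(2T-\tau)|a|_q+\tau\sqrt{q_\mu(a)}.
\]
Thus $q_\mu-q$ is positive semidefinite. On the other hand, both \eqref{eq:in} and \eqref{eq:out} apply to each edge of $\Delta$, so $q_\mu-q$ vanishes in the direction of each edge. Two of these directions are independent. Hence $q_\mu=q$.
\end{proof}

The same construction now controls every orbit.

\begin{proposition}\label{pro:unif}
For every $a\in\R^2$, $\frac1n\sigma([na],x)\to\lambda(a)$ uniformly in $x\in X$.
\end{proposition}

\begin{proof}
By homogeneity we may assume $0<|a|<1$. Let $(x_n)$ be any sequence, indexed by an infinite set of integers. It suffices to show that $v_n(x_n;0,a)\to\lambda(a)$ along a subsequence. Let $\Psi$ consist of all coarse weights, let $\nu_n$ be the law of $p_nx_n$, and let $D$ be a limit metric.

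By Lemma \ref{lem:avg} and Proposition \ref{pro:q}, $D(z,z')\leq|z-z'|_q$ everywhere. Together with Lemma \ref{lem:far}(2), this gives $D(sa,ta)=(t-s)|a|_q$ for all $s<t$. Put
\[
V_n(s,t)=\frac{v_n(\cdot\,;sa,ta)}{t-s}\in L^2(\nu_n;\R^d).
\]
The norms of these vectors all tend to $|a|_q$. For $r<s<t$, inequality \eqref{eq:horn} says that the norm of $V_n(r,t)$ is at most that of a fixed proper convex combination of $V_n(r,s)$ and $V_n(s,t)$. By uniform convexity,
\[
\|V_n(r,s)-V_n(s,t)\|\to0.
\]
Apply this to the adjacent intervals $[s,t]$, $[t,T]$ and $[T,T+1]$, with $T$ large. Lemma \ref{lem:far}(1) then gives $\|V_n(s,t)-\lambda(a)\|\to0$ for all $s<t$.

We can therefore choose $y_n\in\supp\nu_n$ such that $v_n(y_n;sa,ta)\to(t-s)\lambda(a)$ for all $0\leq s<t\leq1$. The segment $[0,a]$ lies in the interior of $\Delta$, so the orbits of $x_n$ and $y_n$ are exponentially close along it. Lemma \ref{lem:shadow} finishes the proof.
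\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Let $A$ be as in the theorem. Each element of $A$ lies in a discrete subgroup isomorphic to $\Z^2$. By Proposition \ref{pro:unif} and equicontinuity in the direction,
\begin{equation}\label{eq:unif}
\sup_{x\in X}|\sigma(a,x)-\lambda(a)|=o(|a|)\qquad(a\in A,\ a\to\infty).
\end{equation}

Choose $a\in A$ at which the distinct Lyapunov functionals $\chi$ of $m$ take distinct values. By \eqref{eq:unif}, the singular values of $\cA(na,x)$ have a uniform exponential gap at each index where $\lambda(a)$ drops. By the theorem of Bochi and Gourmelon \cite[Theorem A]{BG}, such gaps give a dominated splitting $E=\bigoplus E_\chi$ for the map $a$. It agrees $m$-almost everywhere with the Oseledets splitting, so it is $A$-invariant.

The splitting is H\"older by the usual interpolation argument. Indeed, its fast and slow filtrations are limits, at an exponential rate, of filtrations by singular subspaces of $\cA(\pm na,\cdot)$, whose H\"older norms grow at most exponentially. Applying \eqref{eq:unif} to each $E_\chi$ gives the stated estimates. \qed

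\section{Proof of the main theorem}\label{sec:proof}

We return to actions of type (N) or (W). In both cases the groups $U^\gamma$ generate $G$. Let $Z$ be the connected subgroup with Lie algebra $\g_0$. It is trivial in case (N). In case (W) it contains and centralizes $A$.

By Theorem \ref{thm:B} it suffices to treat each $E_\chi$ separately. After multiplying the cocycle by $e^{-\chi(a)}$, we may assume that
\begin{equation}\label{eq:sub}
\|\cA(a,x)\|\leq C_\eps e^{\eps|a|}\qquad\text{for every }\eps>0.
\end{equation}

A \emph{lift} is an element $g\in G$ together with a H\"older automorphism $F$ of $E$ covering $x\mapsto gx$. For $a\in A$, write $F_a=\cA(a)F\cA(a)^{-1}$; this is a lift of $\phi_a(g)$. By \eqref{eq:sub}, conjugation by $\cA(a)$ distorts the supremum norm only subexponentially. This gives the following principle.
\begin{itemize}
\item[$(*)$] A bundle map $F$ covering the identity equals $\Id$ if, for some $a\in\R^k$, $\|F_{[na]}-\Id\|_\infty$ decays exponentially.
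\end{itemize}

\subsection*{Holonomies}

For $u\in U_a^-$, define $\hat u(x):E_x\to E_{ux}$ by
\[
\hat u(x)=\lim_n\cA(-[na],[na]ux)\,\cA([na],x).
\]
By \eqref{eq:sub}, consecutive terms differ by at most $C_\eps e^{\eps n}d([na]ux,[na]x)^\theta$. So the convergence is exponential, locally uniformly in $u$. The $n$th term has H\"older norm at most $e^{Cn}$ in $(u,x)$, so the limit is locally H\"older in $(u,x)$. The same estimate shows that $(\hat u)_b=\widehat{\phi_b(u)}$ for $b\in A$. It then follows from $(*)$ that $u\mapsto\hat u$ is a homomorphism on $U_a^-$, and that $\hat u$ does not depend on $a$.

An element $u\in U^\gamma$ is moved into the unit ball by some $\phi_b$ with $|b|=O(\log(2+|u|))$. Hence, for a fixed exponent $\theta'>0$,
\begin{equation}\label{eq:hol}
\|\hat u\|_\infty\leq C_\eps(2+|u|)^\eps,\qquad\|\hat u\|_{\theta'}\leq(2+|u|)^C.
\end{equation}

\begin{lemma}\label{lem:mautner}
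Let $F$ be a lift of $g$, and let $a\in\R^k$. Suppose that $g$ normalizes $U_a^-$, and that for some exponent the H\"older norms of $F_{[na]}$ are at most $e^{o(n)}$. Then $F\hat uF^{-1}=\widehat{gug^{-1}}$ for all $u\in U_a^-$.
\end{lemma}

\begin{proof}
Both sides cover the same map. After conjugation by $[na]$, the elements $u$ and $gug^{-1}$ become exponentially small. By the bound on $F_{[na]}$, both sides become exponentially close to the identity. Apply $(*)$.
\end{proof}

Let $\hat G$ be the group generated by all the lifts $\hat u$, and let $\cC$ be the group of lifts of $e$ that commute with $\hat G$. A \emph{$\gamma$-word} is a product of lifts $\hat u$ with $u\in U^\gamma\cup U^{-\gamma}$. Here $U^{-\gamma}$ is trivial if $-\gamma$ is not a coarse weight.

\begin{lemma}\label{lem:words}
If a $\gamma$-word $F$ lifts an element $z\in Z$, then $F\hat uF^{-1}=\widehat{zuz^{-1}}$ for all $\beta$ and all $u\in U^\beta$. In particular, $F\in\cC$ if $z=e$.
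\end{lemma}

\begin{proof}
We first note that $U_a^+$ has dense orbits for every $a\neq0$. Given $x$ and a ball $B$, apply \eqref{eq:mix} to a bump function of radius $e^{-\eps n}$ at $(-[na])x$, with $\eps$ small. We find $g$ of size $e^{-\eps n}$ with $\phi_{[na]}(g)x\in\frac12B$. Write $g=g'u$, with $u\in U_a^+$ and $g'$ a small element in the neutral and stable directions. Then $\phi_{[na]}(g')\to e$, so $\phi_{[na]}(u)x\in B$ for large $n$.

Let $\mathcal V$ be the space of H\"older sections of $\operatorname{End}E$ that commute with $\hat u$ for all $u\in U^\beta$ and all $\beta\neq\pm\gamma$. It is $A$-invariant. Since $k\geq2$, we can take $a\neq0$ in $\ker\gamma$ above. This shows that a section in $\mathcal V$ is determined by its value at one point, so $\mathcal V$ is finite dimensional.

Suppose that $z=e$. For $a\in\ker\gamma$, the conjugate $F_{[na]}$ is a $\gamma$-word of fixed length whose letters have polynomial size. By \eqref{eq:hol} and Lemma \ref{lem:mautner}, $F$ commutes with the holonomies along $U_a^-$. Varying $a$ in $\ker\gamma$, we get $F\in\mathcal V$. On $\mathcal V$, a H\"older norm is equivalent to the supremum norm. Hence $F_{[na]}$ has H\"older norm at most $e^{o(n)}$ for \emph{every} $a$, and Lemma \ref{lem:mautner} gives $F\in\cC$.

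For general $z$ we have $\phi_a(z)=z$, so $F_aF^{-1}$ is a $\gamma$-word lifting $e$. It therefore lies in $\mathcal V$, and its supremum norm is at most $e^{o(|a|)}$. Again Lemma \ref{lem:mautner} applies for every $a$.
\end{proof}

\begin{proposition}\label{pro:central}
The kernel of $\hat G\to G$ is central. In case \textup{(W)} it is trivial.
\end{proposition}

\begin{proof}
Put $\cC_0=\cC\cap\hat G$. The Lie algebra $\g_0$ is spanned by the brackets $[\g_\alpha,\g_{-\alpha}]$. So the words in Lemma \ref{lem:words} generate a group that maps onto $Z$, and by that lemma its kernel lies in $\cC_0$. We obtain a homomorphism $z\mapsto\hat z\in\hat G/\cC_0$, which satisfies $\hat z\hat u\hat z^{-1}=\widehat{zuz^{-1}}$.

If no weight vanishes at $a$, define a map from a neighborhood of $e$ to $\hat G/\cC_0$ by
\[
s_a(u^-zu^+)=\hat u^-\hat z\hat u^+\qquad(u^\pm\in U_a^\pm,\ z\in Z).
\]
Let $a,a'$ lie in adjacent chambers, separated by $\ker\gamma$, and let $a_0$ be a generic point of their common wall. Write $g=v^-g_0v^+$, with $v^\pm\in U^\pm_{a_0}$ and $g_0\in U^{-\gamma}ZU^\gamma$. Then $s_a(g)=\hat v^-s_a(g_0)\hat v^+$, and likewise for $a'$. The element $s_a(g_0)s_{a'}(g_0)^{-1}$ covers $e$, and has the form $F\hat z$ for a $\gamma$-word $F$. Since $F$ lifts $z^{-1}$, this element is trivial in $\hat G/\cC_0$. Thus, near $e$, the map $s=s_a$ does not depend on $a$.

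Choosing $a$ with $\beta(a)>0$, we see that $s(gu)=s(g)\hat u$ for small $g$ and small $u\in U^\beta$. Similarly $s(gz)=s(g)\hat z$. So $s$ is a local homomorphism. As $G$ is simply connected, it extends to a homomorphism $G\to\hat G/\cC_0$. This sends $u$ to $\hat u$, so it is inverse to the projection. The kernel of $\hat G\to G$ is therefore $\cC_0$.

Some product map $U^{\gamma_1}\times\dots\times U^{\gamma_N}\to G$ is a submersion at a point over $e$. It follows that $\hat G\to G$ has local sections that act on $E$ with H\"older dependence on $g$. Also $\cC$ is the group of units of a finite dimensional algebra. Hence $\hat G\cC$ is locally Euclidean, so it is a Lie group, and its path connected subgroup $\hat G$ is an analytic subgroup. In case (W), the relations $[\hat a,\hat u]=\widehat{[a,u]}$, $a\in A$, show that $\hat G$ is perfect. A connected perfect central Lie extension of a simply connected semisimple group is trivial, by Whitehead's lemma.
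\end{proof}

\subsection*{The isotropy representation}

Let $x_0=e\Gamma$ and fix a frame $f_0:\R^d\to E_{x_0}$. The preimage $\hat\Gamma$ of $\Gamma$ in $\hat G$ acts on $E_{x_0}$. In the frame $f_0$ this is a representation $\tau:\hat\Gamma\to\GL_d(\R)$.

\begin{proposition}\label{pro:compact}
The image of $\tau$ is relatively compact.
\end{proposition}

\begin{proof}
In case (N), $\hat G$ is nilpotent. Write $g\in\hat\Gamma$ as a word in finitely many lifts $\hat u_i$. By commutator collection, $g^n$ is a product of boundedly many powers of the $\hat u_i$, with exponents polynomial in $n$. By \eqref{eq:hol},
\[
\|\tau(g)^n\|\leq C_\eps(1+|n|)^\eps\qquad(n\in\Z,\ \eps>0).
\]
So every $\tau(g)$ is semisimple, with eigenvalues of modulus one. A nilpotent linear group of semisimple elements has a finite index subgroup that is diagonalizable over $\mathbb C$. Hence $\tau$ is bounded.

In case (W) we have $\hat\Gamma=\Gamma$. Let $S<\Gamma$ be the kernel of the covering from $G$ to the original group with finite center. We claim that
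\begin{equation}\label{eq:H1}
H^1(\Gamma,V)=0\quad\text{for every finite dimensional orthogonal representation }V.
\end{equation}
For $\Gamma/S$ this is a theorem of Margulis \cite[Chapter IX]{Ma}; it is also contained in \cite[Theorem A]{CRH}. To pass to $\Gamma$, take $V$ irreducible. If the central subgroup $S$ acts nontrivially, the cohomology vanishes. If it acts trivially, a cocycle restricts to a homomorphism $S\to V^\Gamma$, so only $V=\R$ remains to be considered. A homomorphism $\Gamma\to\R$ induces a cocycle on $G\times X$, whose integral over $X$ is a homomorphism $G\to\R$ with the same restriction to $S$. This restriction is therefore zero, and \eqref{eq:H1} follows.

Next, each $a\in A\subset G$ is a product of boundedly many elements of the groups $U^\gamma$, of size $e^{O(|a|)}$. This is the usual formula for a diagonal matrix, applied in the copies of $\mathfrak{sl}_2$ of the simple roots. By \eqref{eq:hol}, its lift $\hat a\in\hat G$ satisfies $\|\hat a\|_\infty\leq C_\eps e^{\eps|a|}$.

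Let $\tau'$ be an irreducible subquotient of $\tau\otimes\mathbb C$. By \eqref{eq:H1} we have $|\det\tau'|=1$, so $S$ acts by scalars of modulus one. The Cartan decomposition gives $G=S\,\Omega A\,\Omega$ with $\Omega$ compact, and for $g\in\Gamma$ the $A$-component of $g^n$ has size $O(|n|)$. Thus $\tau'(g)^n$ grows subexponentially, and the eigenvalues of $\tau'(g)$ have modulus one. An irreducible linear group with bounded traces is bounded, by Burnside's theorem. So every $\tau'$ is unitarizable. By \eqref{eq:H1}, $\tau\otimes\mathbb C$ is their direct sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $K_0$ be the closure of $\tau(\hat\Gamma)$. For $\hat g\in\hat G$ over $g$, put $P_0(gx_0)=\hat gf_0K_0$. This is a well defined field of frames modulo $K_0$. It is H\"older, because $\hat G\to G$ has H\"older local sections. We claim that there is a continuous homomorphism $r$ from $A$ to the normalizer of $K_0$ with
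\[
\cA(a,x)P_0(x)=P_0(ax)\,r(a).
\]
In case (N), $A$ fixes $x_0$ and normalizes $\hat G$, and we let $r(a)$ be the matrix of $\cA(a,x_0)$. In case (W), $\hat a$ and $\cA(a)$ conjugate each $\hat u$ in the same way. So $a\mapsto\hat a^{-1}\cA(a)$ is a homomorphism into $\cC$, and we let $r(a)$ be the matrix of $\hat a^{-1}\cA(a)$ at $x_0$.

In both cases $r$ grows subexponentially. Its Jordan decomposition is therefore $r(a)=\kappa(a)\rho(a)$, with $\kappa$ elliptic and $\rho$ unipotent. The normalizer of $K_0$ is algebraic, so it contains both factors. For $h\in K_0$, the map $n\mapsto\rho(a)^nh\rho(a)^{-n}$ is polynomial and bounded, hence constant. Thus $\rho$ commutes with the compact group $K=K_0\overline{\kappa(A)}$, and $P=P_0K$ satisfies the required equation. To finish, restore the factors $e^{\chi(a)}$ and take the direct sum over $\chi$.
\end{proof}

\subsection*{From abelian subgroups to lattices}

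\begin{lemma}\label{lem:meas}
Over an action of type \textup{(N)}, every measurable invariant section $w$ of a H\"older linear cocycle agrees almost everywhere with a H\"older section.
\end{lemma}

\begin{proof}
By Poincar\'e recurrence, the components of $w$ in the bundles $E_\chi$ with $\chi\neq0$ vanish. So we may assume \eqref{eq:sub}. The field $P$ constructed above defines a $\hat G$-invariant inner product on $E$. It also gives a factorization $\cA(a)=\mathcal K(a)N(a)$ into commuting factors, where $\mathcal K(a)$ is isometric and $N(a)\in\cC$ is unipotent.

We have $\|w((na)x)\|=\|N(a)^nw(x)\|$, so recurrence gives $N(a)w=w$. Hence $\|w\|$ is invariant, and so constant, and $w$ is a $\mathcal K$-invariant vector of $L^2(X,E)$. For $u\in U^\gamma$ and $a\in A$,
\[
\|\hat uw-w\|_{L^2}=\|\widehat{\phi_a(u)}w-w\|_{L^2},
\]
and the right side tends to zero as $\phi_a(u)\to e$. So $w$ is $\hat G$-invariant. Choose a H\"older local section $g\mapsto\hat g$ near any point of $G$. By Fubini's theorem there is $x$ with $w(gx)=\hat gw(x)$ for almost every $g$ in its domain, which proves the lemma.
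\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The cocycle superrigidity theorem \cite[Theorem 1.4]{FM} gives $\pi$, $K$, a measurable map $B:X\to\GL_d(\R)$ and a cocycle $c$ with values in $K$, such that
\[
\cA(g,x)B(x)=B(gx)\pi(g)c(g,x)\quad\text{almost everywhere}.
\]
For $j\geq1$, put $w_j(x)=\int_K(B(x)h)^{\otimes j}\,dh$. This is a measurable invariant section of the H\"older cocycle $(\cA\otimes\pi^*)^{\otimes j}$. By Lemma \ref{lem:meas}, applied to the subgroup of type (N), it is H\"older. So every right $K$-invariant polynomial in $B(x)$ agrees almost everywhere with a H\"older function.

In particular $B$ is essentially bounded. The same argument for the dual cocycle shows that $B^{-1}$ is essentially bounded. Since $K$ acts freely on $\GL_d(\R)$, finitely many invariant polynomials embed $\GL_d(\R)/K$ smoothly in a Euclidean space \cite{Sch}. Therefore $P=BK$ has a H\"older version. The equation in the corollary holds almost everywhere, and hence everywhere.
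\end{proof}

\begin{thebibliography}{BRHW}

\bibitem[BG]{BG} J.~Bochi and N.~Gourmelon, \emph{Some characterizations of domination}, Math. Z. 263 (2009), 221--231.

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BFH]{BFH} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022), 891--940.

\bibitem[BRHW]{BRHW} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, \emph{Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. 19 (2023), 455--540.

\bibitem[CRH]{CRH} P.~D.~Carrasco and F.~Rodriguez-Hertz, \emph{Thermodynamic formalism for quasimorphisms: lattices in higher rank semisimple Lie groups}, arXiv:2603.28535.

\bibitem[DK]{DK} D.~Damjanovi\'c and A.~Katok, \emph{Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\R^k$ actions}, Discrete Contin. Dyn. Syst. 13 (2005), 985--1005.

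\bibitem[DX]{DX} D.~Damjanovi\'c and D.~Xu, \emph{Diffeomorphism group valued cocycles over higher-rank abelian Anosov actions}, Ergodic Theory Dynam. Systems 40 (2020), 117--141.

\bibitem[DG]{DG} J.~DeWitt and A.~Gogolev, \emph{Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms}, Geom. Funct. Anal. 34 (2024).

\bibitem[EF]{EF} A.~Eskin and B.~Farb, \emph{Quasi-flats and rigidity in higher rank symmetric spaces}, J. Amer. Math. Soc. 10 (1997), 653--692.

\bibitem[FL]{FL} R.~Feres and F.~Labourie, \emph{Topological superrigidity and Anosov actions of lattices}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998), 599--629.

\bibitem[FM]{FM} D.~Fisher and G.~Margulis, \emph{Local rigidity for cocycles}, Surveys in Differential Geometry VIII, International Press, 2003, 191--234.

\bibitem[GS]{GS} A.~Gorodnik and R.~Spatzier, \emph{Mixing properties of commuting nilmanifold automorphisms}, Acta Math. 215 (2015), 127--159.

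\bibitem[Kai]{Kai} V.~Kaimanovich, \emph{Lyapunov exponents, symmetric spaces, and a multiplicative ergodic theorem for semisimple Lie groups}, J. Soviet Math. 47 (1989), 2387--2398.

\bibitem[Ka]{Ka} B.~Kalinin, \emph{Liv\v sic theorem for matrix cocycles}, Ann. of Math. 173 (2011), 1025--1042.

\bibitem[KN]{KN} A.~Katok and V.~Ni\c tic\u a, \emph{Rigidity in higher rank abelian group actions, Vol.~I}, Cambridge University Press, 2011.

\bibitem[KNT]{KNT} A.~Katok, V.~Ni\c tic\u a and A.~T\"or\"ok, \emph{Non-abelian cohomology of abelian Anosov actions}, Ergodic Theory Dynam. Systems 20 (2000), 259--288.

\bibitem[KS]{KS} A.~Katok and R.~Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES 79 (1994), 131--156.

\bibitem[KeSa]{KeSa} D.~Kelmer and P.~Sarnak, \emph{Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\R)$}, J. Eur. Math. Soc. 11 (2009), 283--313.

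\bibitem[KM]{KM} D.~Kleinbock and G.~Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser.~2, 171 (1996), 141--172.

\bibitem[KoS]{KoS} N.~Korevaar and R.~Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993), 561--659.

\bibitem[Ma]{Ma} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[MS]{MS} S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995), 149--159.

\bibitem[Ra]{Ra} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991), 545--607.

\bibitem[RHW]{RHW} F.~Rodriguez Hertz and Z.~Wang, \emph{Global rigidity of higher rank abelian Anosov algebraic actions}, Invent. Math. 198 (2014), 165--209.

\bibitem[Sch]{Sch} G.~Schwarz, \emph{Smooth functions invariant under the action of a compact Lie group}, Topology 14 (1975), 63--68.

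\bibitem[VW]{VW} K.~Vinhage and Z.~J.~Wang, \emph{Local rigidity of higher rank homogeneous abelian actions: a complete solution via the geometric method}, Geom. Dedicata 200 (2019), 385--439.

\end{thebibliography}

\end{document}
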